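\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\dist}{dist}

\title{Crystallisation on the real line under generic pair potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ventevogel and Nijboer proved that several families of pair potentials have equally spaced ground states in one dimension, and Edwin recently found a family whose ground states are periodic arrays of clusters. Hamrick and Radin, on the other hand, constructed potentials on the line whose ground states are not periodic. We prove that periodicity is the generic behaviour. Fix a pressure $p>0$ and an exponent $q>3$. Among superstable $C^2$ pair potentials decaying faster than $|x|^{-q}$, an open and dense set crystallises: the $N$-particle minimisers converge locally to finitely many periodic configurations, and these are exact ground states. No convexity, monotonicity or Fourier positivity is assumed, and particles may coincide. The result extends to generic perturbations of singular potentials such as that of Lennard-Jones. To our knowledge, this is the first proof of crystallisation for generic pair potentials in any dimension.
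\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The crystal problem asks why the configurations of least energy of a large particle system should be periodic \cite{Radin,BL}. Its simplest setting is that of identical particles on the line, interacting through an even pair potential $f$. A configuration $C=(x_i)_{i\in\Z}$, in which repetitions are allowed, has \emph{density} $\rho$ if $\#(C\cap[-r,r])/2r\to\rho$. Following \cite{CKMRV,Edwin}, its \emph{lower $f$-energy} is
\begin{equation}
E_f(C)=\liminf_{r\to\infty}\frac{1}{\#(C\cap[-r,r])}\sum_{\substack{x_i,x_j\in[-r,r]\\ i\ne j}}f(x_i-x_j).
\end{equation}
We call $C$ a \emph{ground state} if no configuration of the same density has smaller lower $f$-energy. We call it \emph{periodic} if, in increasing order, $x_{i+n}=x_i+P$ for some $n\ge 1$, $P>0$ and all $i$.

Periodicity is known for potentials with special structure. Ventevogel and Nijboer \cite{V,VN} proved that equally spaced points are optimal for convex repulsive potentials and for mixtures of Gaussians; see also \cite{CK}. Gardner and Radin \cite{GR} treated the Lennard-Jones potential. For bounded potentials the particles may pile up. S\"ut\H{o} \cite{Suto} proved this for a class of potentials of finite range. Edwin \cite{Edwin} proved it for $f_\alpha(x)=(1+x^\alpha)^{-1}$ with $\alpha>2$ even: there is a spacing $s_\alpha$ such that placing $n$ particles at each point of $s_\alpha\Z$ gives a ground state. The universal optimality theorems in dimensions $8$ and $24$ \cite{CKMRV}, and the one recently announced in the plane \cite{OAI}, likewise concern a special cone of potentials.

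No theorem can cover all potentials. Hamrick and Radin \cite{HR} found potentials on the line with non-periodic ground states, arbitrarily close to one that crystallises. For lattice gases on $\Z$ with finite range, periodic ground states always exist because there are finitely many local states \cite{RS}, but this argument has no analogue when positions vary continuously. Blanc and Lewin \cite[Section 2]{BL} observe that no generic class of potentials is known to crystallise, and that the conditions for crystallisation are not understood even on the line. This leads to the following question.

\begin{question}\label{q}
Does a typical pair potential on the line have periodic ground states?
\end{question}

To make this precise, fix $q>3$. Let $\mathcal B$ be the Banach space of even $C^2$ functions $f:\R\to\R$ for which $(1+|x|)^q(|f|+|f'|+|f''|)\to0$ as $|x|\to\infty$, and let $\|f\|$ be the supremum of this quantity. Smooth compactly supported functions are dense in $\mathcal B$. A potential is \emph{superstable} \cite{Ruelle} if there are $A,A'>0$ such that every finite configuration satisfies
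\begin{equation}\label{ss}
\sum_{i<j}f(x_i-x_j)\ge\sum_{k\in\Z}\left(An_k^2-A'n_k\right),\qquad n_k=\#\{i:k\le x_i<k+1\}.
\end{equation}
This is the usual condition preventing collapse. Adding $g$ to $f$ changes the left side by at most $C\|g\|\sum n_k^2$, so the superstable potentials form an open set $\mathcal S\subset\mathcal B$. It contains every $f\in\mathcal B$ with $f\ge0$ and $f(0)>0$, and in particular $f_\alpha$ for $\alpha>q$.

We control the density through a pressure $p>0$. The \emph{enthalpy} of $N$ particles is
\begin{equation}
H(x_1,\dots,x_N)=\sum_{i<j}f(x_i-x_j)+p\left(\max_i x_i-\min_i x_i\right).
\end{equation}

\begin{definition}\label{def}
We say that $f$ \emph{crystallises at pressure $p$} if there is a finite non-empty set $\mathcal Y$ of periodic configurations with the following properties.
\begin{enumerate}
\item[(a)] Every $Y\in\mathcal Y$ is a ground state.
\item[(b)] Fix $r\in\mathbb N$ and $\eta>0$, and let $X_N$ minimise $H$ among $N$-point configurations. For all but $o(N)$ particles of $X_N$, the $r$ gaps on either side are within $\eta$ of the corresponding gaps around a particle of some $Y\in\mathcal Y$.
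\end{enumerate}
\end{definition}

Our main result answers Question \ref{q} affirmatively.

\begin{theorem}\label{main}
For every $p>0$, there is an open and dense set of potentials in $\mathcal S$ that crystallise at pressure $p$.
\end{theorem}

\begin{corollary}\label{allp}
Every $f$ in a dense $G_\delta$ subset of $\mathcal S$ crystallises at an open and dense set of pressures, and has periodic ground states of arbitrarily high density.
\end{corollary}

\begin{corollary}\label{sing}
Let $f_0$ be even and $C^2$ away from the origin, with $f_0(x)\to f_0(0)=+\infty$ as $x\to0$. Suppose that it agrees with a member of $\mathcal B$ for $|x|\ge1$. Let $\mathcal S(f_0)$ be the open set of $g\in\mathcal B$ such that $f_0+g$ is bounded below by a member of $\mathcal S$. For every $p>0$, the potential $f_0+g$ crystallises at pressure $p$ for all $g$ in an open and dense subset of $\mathcal S(f_0)$.
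\end{corollary}

For example, if $f_0(x)=x^{-12}-x^{-6}$ and $q<6$, then $0\in\mathcal S(f_0)$.

\begin{remark}
The theorem does not decide whether a particular potential crystallises, and we do not treat zero pressure. It makes no assertion at densities where two phases coexist. The dense set is dense in the $C^2$ norm; our method does not give density in $C^3$.
\end{remark}

The closest earlier results are in dynamics. Contreras \cite{Contreras} proved that a generic Lipschitz function over an expanding map is minimised on a periodic orbit. Ma\~n\'e conjectured the analogous statement for Lagrangian systems \cite{Mane96}; see \cite{FR,CFR} for progress. We take from \cite{Contreras} the plan of first finding periodic orbits that are optimal up to a superpolynomially small error, and then perturbing to make one exactly optimal. Our Lemma \ref{cycle} is a measure-theoretic form of the counting argument of Bressaud and Quas \cite{BQ}. Its use follows the closing argument of Katok \cite{Katok} and the variable-resolution partitions of Ma\~n\'e \cite{Mane81}.

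Two difficulties are particular to our problem. There is no hyperbolicity to start from, and we may only perturb a function of one distance, so we cannot add a penalty supported near a chosen configuration. The main new step is a $C^2$-small pair potential that creates the missing hyperbolicity.

In Section \ref{s:stat} we pass to stationary sequences of gaps and state a stronger form of Theorem \ref{main}. Section \ref{s:structure} divides its proof into two propositions. Sections \ref{s:est}--\ref{s:hess} develop the tools, and Sections \ref{s:close} and \ref{s:lock} prove the propositions. The only outside results used are the ergodic theorem, the ergodic decomposition and elementary properties of Shannon entropy.

\section{Finite and stationary energy}\label{s:stat}

Minimisers of $H$ exist because $p>0$. We first bound their local density and their gaps.

\begin{lemma}\label{apriori}
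Let $\Lambda^{-1}\le p\le\Lambda$. Let $F$ be even and continuous, satisfy \eqref{ss}, and satisfy $F(x)\ge-\Lambda(1+|x|)^{-q}$. Suppose also that $F$ is $C^1$ for $|x|\ge1$, with $|F|+|F'|\le\Lambda|x|^{-q}$ there. There are $m,R,C_0\ge1$, depending only on $A,A',\Lambda,q$, such that every minimiser $x_1\le\dots\le x_N$ for $F$ satisfies
\[
x_{i+m}-x_i\ge1,\qquad x_{i+1}-x_i\le R,\qquad F(x_i-x_j)\le C_0\quad(i\neq j).
\]
\end{lemma}

\begin{proof}
Let $M=\max_k n_k$, and translate so that $M=n_0$. Take any subset $Y$ of the particles and move it to the right of the others, with spacing $d\ge2$. By minimality, the total energy of the pairs meeting $Y$ is at most $\mu\,\#Y$, where $\mu=pd+CMd^{1-q}$. Choosing for $Y$ the particles in the cells $|k|\le r$ gives
\[
A\sum_{|k|\le r}n_k^2\le(A'+\mu)\sum_{|k|\le r}n_k+C\sum_{|k|\le r<|l|}\frac{n_kn_l}{(1+|k-l|)^q}.
\]
Put $w(k)=(1+|k|/L)^{-2}$ and $\Sigma=\sum_k w(k)n_k^2$. Multiply the inequality by $w(r)-w(r+1)$ and sum over $r\ge0$. Since $|w(k)-w(l)|\le2L^{-1}|k-l|\sqrt{w(k)w(l)}$, we obtain
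\[
A\Sigma\le C(A'+\mu)\sqrt{L\Sigma}+C\Sigma/L.
\]
Fix $L$ so that the last term is at most $A\Sigma/2$. Then $M\le\sqrt\Sigma\le C(1+pd+Md^{1-q})$, and a large fixed $d$ gives $M\le C$. This is the first assertion. The third follows by taking $Y$ to be one particle. Finally, the forces across a gap of length $a>1$ must balance $p$, and they sum to at most $Ca^{2-q}$. This gives the second assertion.
\end{proof}

\subsection{Stationary energy}
An \emph{interaction} is a pair $\Phi=(F,p)\in\mathcal S\times(0,\infty)$, with norm $\|F\|+|p|$. Fix an open ball $\mathcal U$ of interactions so small that Lemma \ref{apriori} holds throughout it with the same constants. Every interaction is the centre of such a ball.

Let $\Phi\in\mathcal U$, and let $H_N$ be the least enthalpy of $N$ particles. Joining two minimisers, or cutting one in two, gives $|H_{N+N'}-H_N-H_{N'}|\le C$. Hence there is a number $h=h(\Phi)$ with
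\begin{equation}\label{hN}
|H_N-hN|\le C.
\end{equation}

We describe a configuration by its gaps $a_i=x_{i+1}-x_i$, and write $T$ for the shift. Let $K$ be the compact set of sequences $a\in[0,R]^\Z$ in which any $m$ consecutive entries have sum at least $1$. A sequence is \emph{tame} if it satisfies the same conditions with $3m$ in place of $m$. Tame sequences form a convex set.

A \emph{bond} is an interval of integers $b=[i,i+k)$ with $k\ge1$. It \emph{starts at} $i$, and we write $|b|=k$. For any sequence $v$, put $v_b=\sum_{l\in b}v_l$. Thus $a_b=x_{i+k}-x_i$ is the \emph{length} of $b$. For tame $a$ we have $a_b\ge|b|/3m-1$, so
\begin{equation}\label{decay}
|F(a_b)|+|F'(a_b)|+|F''(a_b)|\le C\|F\|\,|b|^{-q}.
\end{equation}
Define the enthalpy of one site and the excess of a segment by
\[
\phi_\Phi(a)=pa_0+\sum_{k\ge1}F(a_0+\dots+a_{k-1}),\qquad S(a;s,t)=\sum_{i=s}^{t-1}\left(\phi_\Phi(T^ia)-h\right).
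\]
The function $\phi_\Phi$ is continuous on tame sequences. The sum $\sum_{i=s}^{t-1}\phi_\Phi(T^ia)$ differs from $H(x_s,\dots,x_t)$ by $O(1)$, so \eqref{hN} gives
\begin{equation}\label{lower}
S(a;s,t)\ge-C\qquad\text{for all tame }a.
\end{equation}
It follows that every shift-invariant probability measure $\nu$ on tame sequences has non-negative \emph{excess}
\[
\ex_\Phi(\nu)=\int\phi_\Phi\,d\nu-h(\Phi).
\]
The excess of a periodic sequence means that of the uniform measure on its orbit.

Extend the gaps of an $N$-particle minimiser by ones, and average the resulting sequence over its first $N$ shifts. By \eqref{hN}, every limit of these empirical measures is an invariant measure on $K$ with zero excess. In particular $h(\Phi)=\min_\nu\int\phi_\Phi\,d\nu$, and so
\begin{equation}\label{lip}
|h(\Phi)-h(\Phi')|\le\sup_{a\text{ tame}}|\phi_\Phi(a)-\phi_{\Phi'}(a)|\le C\|\Phi-\Phi'\|.
\end{equation}

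\begin{definition}
A \emph{ground state measure} is an ergodic invariant probability measure on $K$ with zero excess. A \emph{minimal sequence} is a point in the support of a ground state measure.
\end{definition}

We can now state the stronger form of the main theorem.

\begin{theorem}\label{strong}
The ball $\mathcal U$ contains a non-empty open set of interactions each of which has finitely many minimal sequences, all periodic.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(f,p)$ be as in Theorem \ref{strong}, and let $\mathcal Y$ consist of the configurations whose gaps are minimal. Every limit of the empirical measures above has ground state measures as its ergodic components. It is therefore carried by the finitely many minimal sequences, which gives (b).

If $Y\in\mathcal Y$ has density $\rho$, then $\frac12E_f(Y)+p/\rho=h$. If $C$ is any configuration of density $\rho$, applying \eqref{hN} to $C\cap[-r,r]$ gives $\frac12E_f(C)+p/\rho\ge h$. This proves (a).

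Let $\mathcal O$ be the interior of the set of $(f,p)$ such that $f$ crystallises at pressure $p$. We have shown that $\mathcal O$ is dense in $\mathcal S\times(0,\infty)$. It is invariant under $(f,p)\mapsto(\lambda f,\lambda p)$ for $\lambda>0$, so its slice at each fixed $p$ is open and dense in $\mathcal S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{allp}]
Intersect the slices of $\mathcal O$ at rational pressures. For $f$ in this intersection, the set of $p$ with $(f,p)\in\mathcal O$ is open and contains the positive rationals. Equally spaced points with spacing $p^{-1/2}$ show that $h\le C\sqrt p$ for $p\ge1$. Since $E_f\ge-2A'$, the periodic ground states at pressure $p$ have density at least $c\sqrt p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sing}]
Suppose $f_0+g_0\ge f_-\in\mathcal S$, and let $g$ range over a small ball about $g_0$. Given a large $\Gamma$, choose $r_0<1$ with $f_0\ge\Gamma$ on $[-r_0,r_0]$. Choose $\tilde f_0\in\mathcal B$ equal to $f_0$ for $|x|\ge r_0$, with $\Gamma\le\tilde f_0\le f_0$ for $|x|\le r_0$. Then $\tilde f_0+g\ge f_-+g-g_0$, so Lemma \ref{apriori} applies to $\tilde f_0+g$ with $C_0$ independent of $\Gamma$. For $\Gamma$ large, its minimisers therefore have all distances greater than $r_0$. Hence $\tilde f_0+g$ and $f_0+g$ have the same minimisers.

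Apply Theorem \ref{main} to $\tilde f_0+g$, and discard from $\mathcal Y$ any configuration with a gap smaller than $r_0$. This does not affect (b). The remaining configurations have the same energy for both potentials, so (a) follows from $\tilde f_0\le f_0$.
\end{proof}

\section{Structure of the proof}\label{s:structure}

Fix $(f,p)\in\mathcal U$ with $f$ smooth and compactly supported. In Section \ref{s:aux} we construct a compactly supported potential $F_*$, as close to $f$ as we wish, with $\Phi_*=(F_*,p)\in\mathcal U$. Theorem \ref{strong} follows from two properties of this potential.

\begin{proposition}\label{closing}
For every $\kappa>0$ there are arbitrarily large $n$ for which some tame sequence of period $n$ has $\Phi_*$-excess at most $n^{-\kappa}$.
\end{proposition}

\begin{proposition}\label{locking}
Every neighbourhood of $\Phi_*$ contains a non-empty open set of interactions each of which has finitely many minimal sequences, all periodic.
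\end{proposition}

We obtain $F_*$ by adding to $f$ a sequence of small ripples at finer and finer scales. Each ripple is slightly convex, except on narrow ridges where it is concave. If the ripples are translated so as to minimise the ground state enthalpy, then few distances in a ground state can lie on ridges. Long stretches of a ground state therefore lie where the enthalpy is strictly convex. Two ground states that roughly agree on a long interval must then be exponentially close in its middle, and an entropy argument gives Proposition \ref{closing}. For Proposition \ref{locking}, we add a weak pair potential measuring the variance of the number of particles in one period, and show that any failure of periodicity costs more than it gains.

\begin{remark}[Constants]
The letters $c$ and $C$ denote positive constants depending only on $f$, $q$ and $\mathcal U$. They do not depend on the scales $L_j$ or on the period $n$ introduced below. We write $|v|^2=\sum_iv_i^2$ and $Q[v]=\sum_{i,i'}Q_{ii'}v_iv_{i'}$. Test sequences $v$ have finite support.
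\end{remark}

\section{Estimates on minimal sequences}\label{s:est}

Let $\Phi=(F,p')\in\mathcal U$. Suppose that $F=F^\flat+\tau$, where $\|F^\flat\|\le C$ and $F^\flat$ vanishes on $[B/3m-1,\infty)$ for an integer $B\ge m$. Then $F^\flat$ vanishes on bonds with $|b|\ge B$ in tame sequences. We say that positions $s$ and $t$ of a sequence $a$ are \emph{$\zeta$-close} if $|a_{s+i}-a_{t+i}|\le\zeta$ for $0\le i<B$.

\begin{lemma}\label{splice}
Let $a\in K$, and put $\bar\zeta=\zeta+\|\tau\|$. The constants below do not depend on $B$.
\begin{enumerate}
\item[(i)] Concatenate segments $[s_l,t_l)$ of $a$, each with at least $B$ entries, where $t_l$ and $s_{l+1}$ are $\zeta$-close. The result is tame, and its sum $S$ differs from $\sum_lS(a;s_l,t_l)$ by at most $C\bar\zeta$ per junction.
\item[(ii)] If $t-s\ge B$ and $s,t$ are $\zeta$-close, then $S(a;s,t)\ge-C\bar\zeta$.
\item[(iii)] If in addition $a$ is minimal, then $S(a;s,t)\le C\bar\zeta$.
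\end{enumerate}
\end{lemma}

\begin{proof}
Any $3m$ consecutive entries of the concatenation include $m$ consecutive entries of one segment, so it is tame. At most $k$ bonds with $|b|=k$ cross a given junction. If $k<B$, their lengths change by at most $k\zeta$. By \eqref{decay}, the total error is at most $C\zeta\sum_k k^{2-q}+C\|\tau\|\sum_k k^{1-q}$. This proves (i). For (ii), repeat the segment periodically and use \eqref{lower}.

For (iii), let $C'$ be the constant in (i), and suppose that $S(a;s,t)>C'\bar\zeta$. After a slight increase of $\zeta$, both the closeness and this inequality hold, with a fixed margin, on a neighbourhood of $a$. This neighbourhood has positive measure for some ground state measure. A typical sequence for that measure has $S(\,\cdot\,;0,N)=o(N)$, and contains a positive density of such segments separated by at least $B$ entries. Deleting them gives a tame sequence with a segment on which $S\le o(N)-c'N$ for some $c'>0$. This contradicts \eqref{lower}.
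\end{proof}

\begin{lemma}\label{localmin}
If $a$ is minimal, then for every $v$,
\[
p'\sum_iv_i+\sum_b\bigl(F(a_b+v_b)-F(a_b)\bigr)\ge0.
\]
\end{lemma}

\begin{proof}
Suppose that the left side is negative. A typical sequence approximates $a$, to any accuracy and on any given window, at a positive density of places. Choose such places far apart, and add a translate of $v$ at each of them, one at a time, in the configuration $x_0,\dots,x_N$, away from its ends. If the window and the separation are large enough, then by \eqref{decay} each change lowers the enthalpy by a fixed amount. Negative gaps are harmless, since $F$ is even and the outermost particles remain outermost. We obtain enthalpy at most $hN+o(N)-c'N$, contradicting \eqref{hN}.
\end{proof}

For a potential $G$, define the Hessian in the gap variables by
\[
Q_G(a)[v]=\sum_bG''(a_b)v_b^2,\qquad Q_G(a)_{ii'}=\sum_{b\ni i,i'}G''(a_b).
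\]
For tame $a$, \eqref{decay} and $q>3$ give
\begin{equation}\label{Qbound}
|Q_G(a)_{ii'}|\le C\|G\|(1+|i-i'|)^{2-q},\qquad |Q_G(a)[v]|\le C\|G\|\,|v|^2.
\end{equation}
By Lemma \ref{localmin}, a minimal sequence satisfies $p'+\sum_{b\ni i}F'(a_b)=0$ for all $i$. Let $a,a'$ be minimal, and put $u=a'-a$ and $\bar Q=\int_0^1Q_F(a+su)\,ds$. Subtracting the two equations gives $\bar Qu=0$. Hence, for every finite interval $I$,
\begin{equation}\label{cacc}
\bar Q[1_Iu]=-\sum_{i\in I,\ i'\notin I}\bar Q_{ii'}u_iu_{i'}.
\end{equation}

Finally, we note that bonds of moderate length control all the gaps. Put $R_1=2R+4$. Given a tame $a$ and a site $i$, let $b_i'$ be the shortest bond starting at $i+1$ whose length is at least $2$, and let $b_i=\{i\}\cup b_i'$. Both have length in $[2,R_1-2]$, and $v_i=v_{b_i}-v_{b_i'}$. Each bond is used for at most two sites, so
\begin{equation}\label{span}
|v|^2\le4\sum_{b:\ 2\le a_b\le R_1-2}v_b^2.
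\end{equation}

\section{Constructing the auxiliary potential}\label{s:aux}

Let $L_1$ be large, and set
\[
L_{j+1}=L_j^{5/4},\qquad\eps_j=L_j^{-7/4},\qquad\delta_j=L_j^{-30},\qquad t_j=L_j^{-3/2}\delta_j.
\]
Let $\mathcal I_j$ be the union of the intervals $[k\delta_j,(k+1)\delta_j]$, $k\in\Z$, contained in $[1,R_1]$. Let $\mathcal Z_j$ be the set of their midpoints. Consider the function equal to $\eps_j\dist(r,\delta_j\Z)^2$ on $\mathcal I_j$ and to zero elsewhere. Let $w_j$ be its convolution with a standard even mollifier $\varphi_j$ supported in $[-t_j/4,t_j/4]$. Then
\begin{equation}\label{wpp}
w_j''=2\eps_j\,\varphi_j*1_{\mathcal I_j}-2\eps_j\delta_j\sum_{z\in\mathcal Z_j}\varphi_j(\,\cdot-z).
\end{equation}
Given phases $|\theta_j|\le\delta_j$, define
\[
g_j(x)=w_j(|x|-\theta_j),\qquad F^\theta=f+\sum_{j\ge1}g_j.
\]
We call the points of $\mathcal Z_j+\theta_j$ the \emph{$j$-ridges}. From \eqref{wpp},
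\begin{equation}\label{gbounds}
0\le g_j\le\eps_j\delta_j^2,\qquad\|g_j\|\le CL_j^{-1/4},\qquad|g_j'''|\le CL_j^{-1/4}t_j^{-1}.
\end{equation}
Moreover, if $r\ge0$ is more than $t_j/2$ from every $j$-ridge, then
\begin{equation}\label{gconvex}
g_j''(r)\ge0,\qquad\text{and}\qquad g_j''(r)=2\eps_j\ \text{ if }\ \tfrac32\le r\le R_1-\tfrac12.
\end{equation}
Thus $\|F^\theta-f\|\le CL_1^{-1/4}$, and $(F^\theta,p)\in\mathcal U$ for $L_1$ large. Since $\sum_jL_j^{-1/4}t_j^{-1/200}\le C$, the bounds \eqref{gbounds} also give
\begin{equation}\label{holder}
|(F^\theta)''(r)-(F^\theta)''(r')|\le C|r-r'|^{1/200}.
\end{equation}
Fix an integer $B_0\ge m$, independent of $L_1$, such that $B_0/3m-2\ge R_1+1$ and $f$ vanishes on $[B_0/3m-2,\infty)$. Only bonds with $|b|<B_0$ then contribute to $f$ or to any $g_j$.

A site $i$ of a tame sequence is a \emph{$j$-hit} if some bond starting at $i$ has length at distance at most $t_j/2$ from a $j$-ridge. The next lemma chooses the phases so that hits are rare.

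\begin{lemma}\label{hits}
There is a choice of $\theta$ such that, with $F_*=F^\theta$ and $\Phi_*=(F_*,p)$, every invariant probability measure $\nu$ on tame sequences satisfies
\[
\nu(0\text{ is a $j$-hit})\le CL_j^{-3/2}+CL_j^{64}\ex_{\Phi_*}(\nu)\qquad\text{for all }j.
\]
\end{lemma}

\begin{proof}
By \eqref{lip} and \eqref{gbounds}, changing $\theta_j$ changes $h(F^\theta,p)$ by at most $C'\eps_j\delta_j^2$, where $C'$ is a constant. Choose $\theta$ to minimise the continuous function
\[
h(F^\theta,p)+4C'\sum_j\eps_j\theta_j^2
\]
on the compact set $\prod_j[-\delta_j,\delta_j]$. Comparison with $\theta_j=0$ shows that $|\theta_j|\le\delta_j/2$, so we may also compare with $\theta_j\pm t_j$. Use $\nu$ to bound $h$ from above at these two points, and add the inequalities. This gives
\[
0\le2\ex_{\Phi_*}(\nu)+8C'\eps_jt_j^2+\int\sum_{b\text{ starting at }0}D_j(a_b-\theta_j)\,d\nu,
\]
where
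\[
D_j(r)=w_j(r+t_j)+w_j(r-t_j)-2w_j(r)=\int(t_j-|y|)_+\,w_j''(r+y)\,dy.
\]
By \eqref{wpp}, $D_j\le2\eps_jt_j^2$ everywhere, and $D_j\le2\eps_jt_j^2-\frac12\eps_j\delta_jt_j$ within $t_j/2$ of $\mathcal Z_j$. At most $B_0$ bonds contribute. Therefore
\[
\tfrac12\eps_j\delta_jt_j\,\nu(0\text{ is a $j$-hit})\le C\eps_jt_j^2+2\ex_{\Phi_*}(\nu).
\]
Since $t_j/\delta_j=L_j^{-3/2}$ and $\eps_j\delta_jt_j\ge L_j^{-64}$, the lemma follows.
\end{proof}

We fix these phases from now on, and write $F_{<j}=f+\sum_{l<j}g_l$. By \eqref{gbounds},
\begin{equation}\label{third}
|F_{<j}'''|\le CL_j^{26}.
\end{equation}

\section{The positivity of the Hessian}\label{s:hess}

We begin with a version of the IMS localisation formula \cite[Section 3.1]{CFKS} in which the scale varies from site to site.

\begin{lemma}\label{ims}
Let $Q$ be a symmetric matrix with $|Q_{ii'}|\le C$, and $Q_{ii'}=0$ for $|i-i'|\ge B_0$. Let $\ell_i\ge10B_0$ satisfy $|\ell_{i+1}-\ell_i|\le\frac1{10}$. Suppose that, for each $i$, we have $Q[v]\ge\lambda_i|v|^2$ whenever $v$ is supported within $\ell_i$ of $i$. Then, for all $v$,
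\[
Q[v]\ge\sum_i\left(\lambda_i-C\ell_i^{-2}\right)v_i^2.
\]
\end{lemma}

\begin{proof}
Interpolate $\ell$ linearly, and put $\psi(x)=\int_0^x4/\ell$. For $k\in\Z$, let $\chi_k=\cos\frac\pi2(\psi-k)$ where $|\psi-k|\le1$, and $\chi_k=0$ elsewhere. Then $\sum_k\chi_k^2=1$, and the support of $\chi_k$ lies within $\ell_i$ of each of its points $i$. Hence $\sum_kQ[\chi_kv]\ge\sum_i\lambda_iv_i^2$. On the other hand,
\[
Q[v]-\sum_kQ[\chi_kv]=\frac12\sum_{i,i'}Q_{ii'}v_iv_{i'}\sum_k\bigl(\chi_k(i)-\chi_k(i')\bigr)^2,
\]
and the inner sum is at most $C\ell_i^{-2}$ when $|i-i'|<B_0$.
\end{proof}

The ripples of level $j$ and higher have very small height. A minimal sequence is therefore almost stable for the potential $F_{<j}$ that omits them.

\begin{lemma}\label{almost}
Let $(F,p')\in\mathcal U$ with $\|F-F_*\|\le L_j^{-2}$, and let $a$ be minimal for $(F,p')$. Then $Q_{F_{<j}}(a)[v]\ge-CL_j^{-2}|v|^2$ for all $v$.
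\end{lemma}

\begin{proof}
By Lemma \ref{ims} with $\ell_i=L_j^2$, we may assume that $v$ is supported within $L_j^2$ of a site and that $|v|=1$. Put $s=\delta_jL_j^2=L_j^{-28}$. Adding the inequalities of Lemma \ref{localmin} for $sv$ and $-sv$ gives
\[
0\le\sum_b\bigl(F(a_b+sv_b)+F(a_b-sv_b)-2F(a_b)\bigr).
\]
We split $F$ into three parts.
\begin{itemize}
\item By \eqref{third}, $F_{<j}$ contributes at most $s^2Q_{F_{<j}}(a)[v]+Cs^3L_j^{26}$.
\item The sum $\sum_{l\ge j}g_l$ is bounded by $C\eps_j\delta_j^2$, and at most $CL_j^2$ of its bonds are affected. It contributes at most $C\delta_j^2L_j^2=Cs^2L_j^{-2}$.
\item By the decay estimate \eqref{decay}, $F-F_*$ contributes at most $Cs^2L_j^{-2}$.
\end{itemize}
Dividing by $s^2$ proves the lemma.
\end{proof}

Since $\eps_j$ is much larger than $L_j^{-2}$, adding $g_j$ back makes the Hessian positive wherever there are no hits. We use this in two ways.

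\subsection{Positivity along a ground state}
Let $\nu$ be a ground state measure for $\Phi_*$. For a sequence $a$, define
\[
\ell_i=\max\Bigl\{L_1,\ \sup\bigl\{2L_{j+1}-\tfrac1{10}|i-y|:\ j\ge1,\ y\text{ is a $j$-hit of }a\bigr\}\Bigr\}.
\]
If $\ell_0>2L_j$, then for some $l\ge j$ there is an $l$-hit within $20L_{l+1}$ of the origin. Lemma \ref{hits} gives
\[
\nu(\ell_0>2L_j)\le C\sum_{l\ge j}L_{l+1}L_l^{-3/2}\le CL_j^{-1/4}.
\]
Consequently
\begin{equation}\label{logint}
\int\log\ell_0\,d\nu<\infty.
\end{equation}
Let $\Omega$ be the set of sequences in the support of $\nu$ for which the $\ell_i$ are finite. It is invariant and has full measure, and on it $|\ell_{i+1}-\ell_i|\le\frac1{10}$.

\begin{lemma}\label{hardy}
For $a\in\Omega$ and all $v$, we have $Q_{F_*}(a)[v]\ge\frac18\sum_i\ell_i^{-7/4}v_i^2$.
\end{lemma}

\begin{proof}
Fix $i$, and choose $j$ with $L_j\le\ell_i<L_{j+1}$. An $l$-hit with $l\ge j$ within $5\ell_i$ of $i$ would give $\ell_i\ge2L_{j+1}-\ell_i/2$, which is impossible. Let $v$ be supported within $\ell_i$ of $i$. By \eqref{gconvex}, \eqref{span} and Lemma \ref{almost},
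\[
Q_{F_*}(a)[v]\ge\left(\tfrac12\eps_j-CL_j^{-2}\right)|v|^2\ge\tfrac14\ell_i^{-7/4}|v|^2.
\]
Now apply Lemma \ref{ims}. Its error $C\ell_i^{-2}$ is absorbed because $\ell_i\ge L_1$.
\end{proof}

\subsection{Positivity between two minimal sequences}
Put $\sigma=\min(q-3,\frac12)$.

\begin{lemma}\label{between}
Let $(F,p')\in\mathcal U$ with $\|F-F_*\|\le L_j^{-2}$. Let $a,a'$ be minimal for $(F,p')$, and let $I$ be a finite interval. Suppose that, for $j\le l\le j+10$ and every bond $b$ starting within $B_0+1$ of $I$, the interval with endpoints $a_b$ and $a_b'$ is more than $t_l/2$ from every $l$-ridge. Then
\[
\sum_{i\in I}(a_i'-a_i)^2\le C\eps_j^{-1}|I|^{1-\sigma}.
\]
\end{lemma}

\begin{proof}
Put $u=a'-a$. For $i$ within $B_0$ of $I$, consider the bonds $b_i,b_i'$ used in \eqref{span}. Their lengths lie where the $j$-ridges are $\delta_j$ apart, so they change by at most $\delta_j$ between $a$ and $a'$. Hence $|u_i|\le2\delta_j$.

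Let $v$ be supported in $I$, and let $0\le s\le1$. We estimate the Hessian at $a+su$. By Lemma \ref{almost} and \eqref{third}, the contribution of $F_{<j}$ is at least $-CL_j^{-2}|v|^2$. By \eqref{gconvex} and \eqref{span}, that of $g_j+\dots+g_{j+10}$ is at least $\frac12\eps_j|v|^2$. The rest of $F$ has norm at most $L_j^{-2}+CL_{j+11}^{-1/4}\le CL_j^{-2}$, and is controlled by \eqref{Qbound}. Thus $\bar Q[v]\ge\frac14\eps_j|v|^2$. Since $|u_i|\le R$ for all $i$, \eqref{cacc} and \eqref{Qbound} give
\[
\tfrac14\eps_j\sum_{i\in I}u_i^2\le C\sum_{i\in I,\ i'\notin I}(1+|i-i'|)^{2-q}\le C|I|^{1-\sigma}.\qedhere
\]
\end{proof}

\section{Proving Proposition \ref{closing}}\label{s:close}

Let $\nu$ and $\Omega$ be as in Section \ref{s:hess}. In this section only, constants may also depend on $F_*$ and $\nu$. We use Lemma \ref{splice} with $B=B_0$ and $\tau=0$.

Record each gap to a precision adapted to $\ell_i$, by setting
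\[
Z_i=\left(\lceil\ell_i\rceil,\ \bigl\lfloor\lceil\ell_i\rceil^{400}a_i\bigr\rfloor\right).
\]
This is a stationary process with countably many values. A positive integer random variable with finite logarithmic moment has finite Shannon entropy $\mathsf H$. Given the first coordinate of $Z_0$, the second takes at most $R\lceil\ell_0\rceil^{400}+1$ values. Hence \eqref{logint} gives $\mathsf H(Z_0)<\infty$.

Choose $\ell_*$ with $\nu(\lceil\ell_0\rceil>\ell_*)\le\frac1{12}$, and call a site \emph{regular} if $\lceil\ell_i\rceil\le\ell_*$. Let $L$ be a large multiple of $3$. A word $(Z_0,\dots,Z_{L-1})$ is \emph{good} if at least half of the sites in each of its thirds are regular. By Markov's inequality, this has probability at least $\frac12$. The \emph{mark} of a good word is the first regular site of its middle third.

\subsection{Sequences with the same word}

\begin{lemma}\label{contract}
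There is $\lambda>0$, independent of $L$, with the following property. If $a,a'\in\Omega$ have the same good word on $[0,L)$, with mark $y$, then $|a_i-a_i'|\le Ce^{-\lambda L}$ for $y\le i<y+B_0$.
\end{lemma}

\begin{proof}
Put $u=a'-a$, and let $\ell_i$ refer to $a$. On $[0,L)$ we have $|u_i|\le\ell_i^{-400}$. By \eqref{holder}, passing from $a$ to $a+su$ changes $F_*''$ by $O(\ell_i^{-2})$ on each contributing bond near $i$, with an implied constant independent of $L_1$. Lemma \ref{hardy} therefore gives
\[
\bar Q[v]\ge\tfrac1{16}\sum_i\ell_i^{-7/4}v_i^2\qquad\text{for $v$ supported in }[B_0,L-B_0).
\]
Since the word is good, there are intervals
\[
[y,y+B_0)\subset J_0\subset J_1\subset\dots\subset J_r\subset[B_0,L-B_0),\qquad r\ge cL,
\]
with regular endpoints, each extending the previous one by at least $2B_0$ on both sides. Put $E_k=\sum_{i\in J_k}\ell_i^{-7/4}u_i^2$. For $I=J_k$, the right side of \eqref{cacc} involves only sites within $B_0$ of an endpoint of $J_k$, and at those sites $\ell_i\le\ell_*+B_0$. Hence
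\[
E_{k-1}\le E_k\le C(E_{k+1}-E_{k-1}),\qquad\text{so}\qquad E_{k-1}\le\frac{C}{1+C}E_{k+1}.
\]
Since $E_r\le R^2L$, the quantity $E_0$ is exponentially small in $L$. The mark is regular, so the lemma follows.
\end{proof}

\subsection{Short cycles of good words}
Let $W_1,\dots,W_J$ be the words on $J$ consecutive blocks of length $L$. Write $w\prec w'$ if, with positive probability, $W_s=w$ and $W_t=w'$ for some $1\le s<t\le J$.

\begin{lemma}\label{cycle}
One can choose $J=e^{o(L)}$ so that there are good words $w,w'$, possibly equal, with $w\prec w'$ and $w'\prec w$.
\end{lemma}

\begin{proof}
Let $\mathsf h$ be the entropy rate of $(Z_i)$. Then
\[
\mathsf H(W_1)=L\mathsf h+o(L),\qquad\mathsf H(W_1,\dots,W_J)\ge JL\mathsf h.
\]
Suppose that no such words exist. Then almost surely the good words among $W_1,\dots,W_J$ are distinct, and $\prec$ determines their order.

Let $\pi$ be an independent uniform permutation, and put $Y=(W_{\pi(1)},\dots,W_{\pi(J)})$. Given $Y$, the permutation is determined by its values at the entries that are not good. The expected number of these is at most $J/2$, so $\mathsf H(\pi\mid Y)\le\frac J2\log J$. Each entry of $Y$ has the law of $W_1$. Therefore
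\begin{align*}
J\,\mathsf H(W_1)\ge\mathsf H(Y)&=\mathsf H(W_1,\dots,W_J)+\log J!-\mathsf H(\pi\mid Y)\\
&\ge JL\mathsf h+\tfrac J2\log J-J.
\end{align*}
This is false for $J=\lceil\exp(2\mathsf H(W_1)-2L\mathsf h+3)\rceil$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{closing}]
Take $w,w'$ from Lemma \ref{cycle}. By ergodicity, a typical $a\in\Omega$ contains occurrences of $w,w',w',w$, in this order, whose marks $s_1<s_2<s_3<s_4$ satisfy
\[
L/2\le s_2-s_1\le JL,\qquad s_3-s_2\ge B_0,\qquad L/2\le s_4-s_3\le JL.
\]
Put $\zeta=Ce^{-\lambda L}$. By Lemma \ref{contract}, $s_1$ and $s_4$ are $\zeta$-close, as are $s_2$ and $s_3$. Parts (ii) and (iii) of Lemma \ref{splice} give
\[
S(a;s_1,s_2)+S(a;s_3,s_4)=S(a;s_1,s_4)-S(a;s_2,s_3)\le C\zeta.
\]
Alternate the segments $[s_1,s_2)$ and $[s_3,s_4)$ periodically. By Lemma \ref{splice}(i), the result is tame and has excess at most $Ce^{-\lambda L}$. It has a period $n$ with $L\le n\le2JL=e^{o(L)}$. Letting $L\to\infty$ completes the proof.
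\end{proof}

\section{Proving Proposition \ref{locking}}\label{s:lock}

For a large integer $n$, define
\[
\xi=n^{-800},\quad\omega=n^{-q-804},\quad\zeta=\frac{\omega\xi}{n},\quad D=\bigl\lceil(n^4\zeta^{-2})^{1/\sigma}\bigr\rceil,\quad\eta=\frac{\omega\xi}{nD}.
\]
The number $\eta$ is at least a fixed negative power of $n$. By Proposition \ref{closing}, we may therefore choose $n$ arbitrarily large so that some tame sequence $a^*$ of period $n$ has $\Phi_*$-excess at most $\eta$. Put $P=a_0^*+\dots+a_{n-1}^*$, so that $1\le P\le nR$.

A site $i$ of a tame sequence is a \emph{defect} if $|x_{i+n}-x_i-P|>\xi$. This depends only on $a_i,\dots,a_{i+n-1}$.

\subsection{A pair potential that penalises defects}
Let $\chi$ be the convolution of $1_{[0,P]}$ with a standard mollifier supported in $[-\xi/4,\xi/4]$. Put
\[
\Theta(x)=\sum_i\chi(x_i-x),\qquad\Delta(x)=\int\chi(y)\chi(y+x)\,dy.
\]
Thus $\Theta$ is a smoothed count of the particles in a window of length $P$. Its mean square deviation from $n$ is a pair energy, as in \cite{TS,Suto}. Indeed, for an invariant measure $\nu$ on tame sequences, expanding the square gives
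\begin{equation}\label{Pi}
\begin{split}
\Pi(\nu)&:=\lim_{N\to\infty}\frac1N\int\!\!\int_{x_0}^{x_N}(\Theta(x)-n)^2\,dx\,d\nu\\
&\phantom{:}=\int\Bigl(n^2a_0+2\sum_{k\ge1}\Delta(a_0+\dots+a_{k-1})\Bigr)d\nu+\Delta(0)-2nP.
\end{split}
\end{equation}
For $a^*$ we have $\Theta\equiv n$, so $\Pi=0$.

If $x_{i+n}-x_i>P+\xi$, then $\Theta\le n-1$ on $[x_i+\xi/4,x_i+3\xi/4]$. If $x_{i+n}-x_i<P-\xi$, then $\Theta\ge n+1$ on $[x_i-3\xi/4,x_i-\xi/4]$. These intervals have bounded overlap, by tameness. Hence
\begin{equation}\label{Pilower}
\Pi(\nu)\ge c\,\xi\,\nu(0\text{ is a defect}).
\end{equation}

Now set
\[
\Phi^\flat=(F^\flat,p^\flat)=(F_*+2\omega\Delta,\ p+\omega n^2).
\]
The function $\Delta$ is even, smooth and supported in $[-P-1,P+1]$, with $\|\Delta\|\le Cn^q/\xi$. Thus $\|\Phi^\flat-\Phi_*\|\le Cn^{-4}$. It suffices to prove that every $\Phi=(F,p')$ with
\[
\|\Phi-\Phi^\flat\|<\eta^2
\]
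has finitely many minimal sequences, all periodic. Fix such a $\Phi$.

By \eqref{Pi}, the mean enthalpies for $\Phi^\flat$ and $\Phi_*$ differ by $\omega\Pi(\nu)$ plus a constant. Use $a^*$ to bound $h(\Phi^\flat)$ from above, and then apply \eqref{Pilower} and \eqref{lip}. For every invariant probability measure $\nu$ on tame sequences, we obtain
\begin{equation}\label{stab}
\ex_\Phi(\nu)\ge\ex_{\Phi_*}(\nu)+c\,\omega\xi\,\nu(0\text{ is a defect})-2\eta.
\end{equation}

Let $j$ be least with $L_j\ge n$. Then $L_j\le n^{5/4}$, so $\|F-F_*\|\le L_j^{-2}$. For $j\le l\le j+10$ we have $n\le L_l\le n^{12}$, and hence $t_l>2\xi$. We use Lemma \ref{splice} with $\tau=F-F^\flat$ and $B=C_1n$. Here $C_1$ is a fixed integer large enough for the range of $F^\flat$. From now on, minimal sequences and the sums $S$ refer to $\Phi$.

\subsection{Intervals without defects}

\begin{lemma}\label{nohit}
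Let $a$ be minimal, with no defects in $[s,s+2B]$. Then $s$ is not an $l$-hit for any $j\le l\le j+10$.
\end{lemma}

\begin{proof}
If neither $i$ nor $i+1$ is a defect, then $|a_{i+n}-a_i|\le2\xi$. The positions $s$ and $s+B$ are therefore $2C_1\xi$-close. Repeat the segment $[s,s+B)$ periodically. By parts (i) and (iii) of Lemma \ref{splice}, the resulting sequence has $\Phi$-excess at most $C\xi$. By \eqref{stab}, its $\Phi_*$-excess is also at most $C\xi$. Lemma \ref{hits} bounds the frequency of its $l$-hits by
\[
Cn^{-3/2}+Cn^{768}\xi<1/B.
\]
It has period $B$, so it has no $l$-hits at all. Since $B\ge B_0$, the relevant bonds starting at $s$ have the same lengths as in $a$.
\end{proof}

\begin{lemma}\label{shift}
Let $a$ be minimal, $I$ a finite interval and $k\ge1$. Suppose there are no defects within $3B$ of the smallest interval containing $I$ and $I+kn$. Then
\[
\sum_{i\in I}(a_{i+kn}-a_i)^2\le Cn^{35/16}|I|^{1-\sigma}.
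\]
\end{lemma}

\begin{proof}
Let $b$ start within $B_0+1$ of $I$, with $|b|<B_0$, and let $j\le l\le j+10$. By Lemma \ref{nohit}, the lengths $a_b,a_{b+n},\dots,a_{b+kn}$ are all more than $t_l/2$ from every $l$-ridge. As there are no defects, successive lengths differ by at most $2\xi<t_l$. They therefore lie on the same side of every $l$-ridge. Bonds with $|b|\ge B_0$ are longer than $R_1+1$ and lie beyond all ridges. Lemma \ref{between} thus applies to $a$ and $T^{kn}a$, and $\eps_j^{-1}\le n^{35/16}$.
\end{proof}

\subsection{Minimal sequences have no defects}
Suppose that defects have positive probability under a ground state measure for $\Phi$, and let $a$ be a typical sequence. We will shorten the long intervals between its defects until the defects are too frequent for \eqref{stab}.

Let $[s,s')$ be a maximal interval without defects, with $s'-s\ge10D$. Put $I=[s+D,s+2D)$, and let $k$ be greatest with $s+3D+kn\le s'$. The interval $I$ contains at least $D/2B$ disjoint blocks of length $B$. By Lemma \ref{shift}, one of them satisfies
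\[
\sum(a_{i+kn}-a_i)^2\le CBn^{35/16}D^{-\sigma}\le\zeta^2.
\]
If $y$ is the first site of this block, then $y$ and $y+kn$ are $\zeta$-close. Delete the segment $[y,y+kn)$. Since $\|\tau\|\le\zeta$, parts (i) and (ii) of Lemma \ref{splice} show that this raises $S$ by at most $C\zeta$. Fewer than $4D$ sites of $[s,s')$ remain. No defect is destroyed, because the cut is at least $D$ sites from every defect.

Now take the part of $a$ from one defect up to the $N$-th following defect. By the ergodic theorem, it has $S=o(N)$ as $N\to\infty$. Make the deletion above in each of its long intervals, and repeat the result periodically. The last junction contributes $O(1)$. We obtain a tame periodic sequence in which one period has at most $10DN$ sites, at least $N-n$ defects, and $S\le CN\zeta+o(N)$. Applying \eqref{stab} to it gives
\[
c\,\omega\xi(N-n)-20\eta DN\le CN\zeta+o(N).
\]
Divide by $N$ and let $N\to\infty$. Since $\eta D=\zeta=\omega\xi/n$, we get $c\le C/n$, which is false for $n$ large.

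Hence defects have probability zero under every ground state measure. Being a defect is an open condition, so no minimal sequence has a defect.

\subsection{Minimal sequences are periodic}
Let $\nu$ be a ground state measure for $\Phi$. Lemma \ref{shift} now applies with $k=1$ to every minimal sequence and every interval $I$. Integrating, dividing by $|I|$ and letting $|I|\to\infty$ gives
\[
\int(a_n-a_0)^2\,d\nu=0.
\]
Thus every minimal sequence has period $n$.

It remains to show that there are finitely many. By Lemma \ref{nohit}, minimal sequences have no $l$-hits for $j\le l\le j+10$. Suppose that two of them, $a$ and $a'$, satisfy $\sup_i|a_i-a_i'|<t_{j+10}/B_0$. Then corresponding bonds lie on the same side of every such ridge, so Lemma \ref{between} applies on every interval. Both sequences are periodic, so letting $|I|\to\infty$ gives $a=a'$. The minimal sequences therefore correspond to a uniformly separated subset of $[0,R]^n$, which is finite.

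This proves Proposition \ref{locking}, and with it Theorem \ref{strong}. \qed

\end{document}
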